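\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Ham}{\mathit{Ham}}
\newcommand{\RS}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CP}{\mathbf{C}P}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{K-area, Riemann sums and Hofer geometry\\ of conjugacy classes on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Entov bounded from below, by actions of periodic orbits, the Hofer distance $\Upsilon_l$ between the identity and a product of $l$ conjugacy classes of Hamiltonian flows. For the two-sphere we prove new inequalities of this kind and show that for autonomous flows they can be reversed. Up to a universal factor and an additive term of order $l$, the number $\Upsilon_l$ is then the supremum of the Riemann sums of an explicit function of one variable. This determines the Hofer growth rate of every autonomous flow up to a universal factor, and shows that the link quasimorphisms can miss this rate by an arbitrarily large factor. We also characterize the infinite twists of finite energy. The main tool is positivity of intersections between pseudo-holomorphic multisections of different degrees.
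\end{abstract}

\tableofcontents

\section{Introduction and statement of the results}

\subsection{The function $\Upsilon_l$ and earlier estimates for it}

Let $(M,\omega)$ be a closed symplectic manifold. A Hamiltonian $H:S^1\times M\to\mathbf R$ is \emph{normalized} if every $H^t$ has mean value zero. Its flow then has Hofer length $\int_0^1\max|H^t|\,dt$. This length defines the Hofer norm $\|\cdot\|$ on $\Ham(M,\omega)$ and a pseudo-norm on the universal cover. We write $\varphi_H$ for the time-one map and $\CC_H$ for the conjugacy class of the flow in the universal cover. For a tuple $H=(H_1,\dots,H_l)$, Entov \cite{En} introduced
\[
\Upsilon_l(\CC_H)=\inf\{\,\|\varphi_1\cdots\varphi_l\| : \varphi_i\in\CC_{H_i}\}.
\]
Developing the K-area method of Polterovich \cite{Po}, he proved the \emph{action inequalities} \cite[Theorem 1.3.1]{En}. They bound $\Upsilon_l$ from below by the total action of $l$ periodic orbits, provided that these orbits are joined by suitable pseudo-holomorphic sections of a fibration over the sphere with $l$ holes. The inequalities supplied by quantum multiplication are now usually expressed through spectral invariants \cite{Sch,Oh}.

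In this paper $M=S^2$, with total area $1$. Here the spectral inequalities amount, up to an error $O(l)$, to the bound given by a single quasimorphism, that of Entov and Polterovich \cite{EP}. Much stronger bounds came from periodic Floer homology \cite{CHS} and from Floer theory in symmetric products \cite{MS,PS1,CHMSS}.

Let $z:S^2\to[0,1]$ be the height function, scaled so that $\{z\le x\}$ has area $x$. We identify a function $h$ on $[0,1]$ with $h\circ z$. The \emph{link quasimorphisms} $\mu_{k,B}$ of \cite{CHMSS} are homogeneous, $1$-Lipschitz and have uniformly bounded defects. For normalized $h$ one has $\mu_{1,1/2}(\varphi_h)=h(1/2)$ and
\begin{equation}\label{eq-link}
\mu_{k,B}(\varphi_h)=\frac1k\sum_{j=0}^{k-1}h\Big(B+j\,\frac{1-2B}{k-1}\Big),
\qquad k\ge2,\quad \frac1{k+1}\le B<\frac12 .
\end{equation}
They give
\begin{equation}\label{eq-old}
\Upsilon_l(\CC_H)\ge\sup_{k,B}\Big|\sum_i\mu_{k,B}(\varphi_{H_i})\Big|-O(l).
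\end{equation}
To our knowledge this is the best large-scale lower bound available for autonomous Hamiltonians. Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{BFPS} used these quasimorphisms to decide which autonomous flows grow linearly in the Hofer norm; their result does not determine the rate. Recently Polterovich and Shelukhin \cite{PS2} obtained bounds of another kind, which detect maps far from all autonomous ones.

\subsection{The main result}

Throughout, $C$ denotes positive universal constants, and $\iota_{X_H}\omega=-dH$. A function on $[0,1]$ is \emph{even} if it is invariant under $x\mapsto1-x$. The even part of $h$ is denoted by $h^{ev}$.

\medskip\noindent{\bf Symmetrization.}
We use the following result. The function $H^\sharp$ in it is read off from the Reeb graph of $H$.

\begin{thm}[\cite{BFPS}]\label{thm-sym}
To each smooth function $H$ on $S^2$ corresponds an even continuous function $H^\sharp$ on $[0,1]$ with the same mean value, with the following properties.

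{\rm(a)} The map $H\mapsto H^\sharp$ is invariant under $\Ham(S^2)$ and linear on Poisson commuting functions, and $(h\circ z)^\sharp=h^{ev}$.

{\rm(b)} In the Hofer completion of $\Ham(S^2)$, some conjugate of $\varphi_H$ lies within distance $19$ of $\varphi_{H^\sharp}$.
\end{thm}

\noindent{\bf Riemann sums.}
For a continuous function $h$ on $(0,1)$ and $n\ge3$ put
\[
\RS_n(h)=\sup\Big\{\Big|\frac1n\sum_{j=1}^{n-2}h(x_j)\Big| :
\frac jn\le x_j\le\frac{j+1}n\Big\},\qquad \RS(h)=\sup_n\RS_n(h).
\]
Thus the two polar cells are omitted and the sample points are arbitrary. On continuous functions on $[0,1]$, $\RS$ is a norm and $\RS(h)\le\max|h|$.

\begin{thm}\label{thm-main}
There is a universal constant $C$ such that for every $l\ge1$ and all normalized autonomous Hamiltonians $H_1,\dots,H_l$ on $S^2$,
\[
C^{-1}\RS(h)-Cl\ \le\ \Upsilon_l(\CC_H)\ \le\ C\,\RS(h)+Cl,
\qquad h=H_1^\sharp+\dots+H_l^\sharp .
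\]
\end{thm}

No slowness, non-degeneracy or existence of curves is assumed. The lower bound rests on a new action inequality, which holds for time-dependent Hamiltonians as well. For these we put
\begin{equation}\label{eq-hminus}
h_-(x)=\frac12\sum_{i=1}^l\int_0^1\Big(\min_{z=x}H_i^t+\min_{z=1-x}H_i^t\Big)dt .
\end{equation}

\begin{thm}\label{thm-action}
There is a universal constant $C_1$ with the following property. For each $0<r\le1/C_1$ there is a probability density $\kappa_r$ on $[0,1/2]$, vanishing on $[0,2r]$ and at least $1$ on $[C_1r,1/2]$, such that all normalized Hamiltonians $H_1,\dots,H_l$ on $S^2$ satisfy
\[
\Upsilon_l(\CC_H)\ \ge\ \int_0^{1/2}\kappa_r(x)\max_{|y-x|\le r}h_-(y)\,dx-9l .
\]
\end{thm}

The essential feature is the maximum under the integral. The levels in (\ref{eq-link}) form an arithmetic progression, whereas here they move independently of one another.

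\begin{rem}
An error of order $l$ in the lower bound of Theorem~\ref{thm-main} is unavoidable. Indeed, $\Ham(S^2)$ is simple \cite{Ba}, so it is perfect and generated by autonomous maps. Hence $\varphi_H\mapsto H^\sharp$ does not extend to a homomorphism, and there is a relation $\varphi_{H_1}\cdots\varphi_{H_l}=Id$ with $h\ne0$. Since $\pi_1\Ham(S^2)=\mathbf Z_2$, repeating this tuple $2N$ times gives $\Upsilon_{2Nl}=0$, while $\RS$ grows linearly in $N$.

The multiplicative constant is not sharp, and we have not found the exact value of $\lim_{t\to\infty}\|\varphi_{tH}\|/t$. We make no claim for manifolds other than $S^2$.
\end{rem}

\subsection{Multisections and their intersections}

We keep Entov's fibration and replace sections by multisections with boundary on several latitudes. As in \cite{DS,CHMSS}, a multisection is regarded as a map to a symmetric product. Our latitudes do not form a monotone link, so the index of such a curve does not control its area. We bound the area by intersecting the curve with curves of smaller degree. These are controlled in turn by curves of still smaller degree, and the induction closes with a universal constant. (Positivity of the intersections of a single curve with the diagonal of the symmetric product is used in \cite{CHMSS,PS2}.) The upper bound comes from a dyadic packing of rings, in the spirit of Sikorav's trick \cite{Si}.

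The applications are stated in Section~\ref{sec-appl}. The lower bounds are proved in Sections~\ref{sec-multi}--\ref{sec-lower} and the upper bound in Section~\ref{sec-upper}. The existence of the curves is postponed to Section~\ref{sec-exist}.

\section{Applications of Theorem~\ref{thm-main}}\label{sec-appl}

\subsection{Application: two conjugacy classes, growth of flows}

The distance between $\CC_F$ and $\CC_G$ equals $\Upsilon_2(\CC_F,\CC_{-G})$. Replacing $F,G$ by $tF,tG$, with $t\in\mathbf N$, multiplies it by at most $t$. So in this case the additive term disappears from the lower bound. Put $\mathrm{gr}(F)=\lim_{t\to\infty}\|\varphi_{tF}\|/t$.

\begin{cor}\label{cor-growth}
For all normalized autonomous $F$ and $G$,
\begin{gather*}
C^{-1}\RS(F^\sharp-G^\sharp)\le\mathrm{dist}(\CC_F,\CC_G)\le C\,\RS(F^\sharp-G^\sharp)+C,\\
C^{-1}\RS(F^\sharp)\le\mathrm{gr}(F)\le C\,\RS(F^\sharp).
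\end{gather*}
\end{cor}

The gain over (\ref{eq-old}) is unbounded already for $l=1$.

\begin{thm}\label{thm-gap}
For every $N$ there is a smooth normalized function $h$ of the height with $|\mu_{k,B}(\varphi_h)|\le1$ for all $k,B$ and $\mathrm{gr}(h)\ge N$.
\end{thm}

\subsection{Application: twists of finite energy}

A homeomorphism of $S^2$ has \emph{finite energy} if it is the uniform limit of a Hofer-bounded sequence in $\Ham(S^2)$ \cite{CHS}. A smooth function $h$ on $(0,1]$ vanishing on $[1/2,1]$ generates a homeomorphism $\varphi_h$ which rotates each latitude. If $h$ is bounded, then $\varphi_h$ has finite energy. Polterovich and Shelukhin \cite[Section 1.5]{PS1} proved that finite energy forces the primitive of $h$ to be bounded, and raised the problem of closing the gap between these two conditions.

\begin{thm}\label{thm-twist}
The twist $\varphi_h$ has finite energy if and only if $\RS(h)<\infty$.
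\end{thm}

\section{Multisections and admissible vectors}\label{sec-multi}

\subsection{The fibration}

Fix normalized Hamiltonians $H_1,\dots,H_l$ and a number $E>\Upsilon_l(\CC_H)$. Let $\Sigma$ be a compact Riemann surface of genus $0$ with $l$ boundary circles, each parameterized by $t\in S^1$ according to the boundary orientation.

We need one half of the relation between $\Upsilon_l$ and K-area \cite[Sections 3.4--3.6]{En}. There is a $1$-form $\Theta$ on $\Sigma$, with values in normalized functions on $S^2$, which restricts to $H_i^t\,dt$ on the $i$-th boundary circle and whose curvature $F_\Theta$ satisfies $\int_\Sigma\max_{S^2}|F_\Theta|<E$. Indeed, some product of conjugates of the given flows is generated by a Hamiltonian $G$ of length less than $E$. This relation gives a flat connection over the sphere with $l+1$ holes. Fill the last hole with the connection $\beta(s)G^t\,dt$, where $\beta$ is a monotone radial cut-off function. The boundary trivializations extend over $\Sigma$ because the relation holds in the universal cover.

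Choose a $2$-form $\alpha\ge\max_{S^2}|F_\Theta|$ on $\Sigma$ with integral $E$, and put
\[
\Omega=\omega-d\Theta+\alpha\qquad\text{on }\Sigma\times S^2 .
\]
Identify $S^2$ with $\mathbf C\cup\{\infty\}$, preserving the orientation, so that the latitudes become circles about $0$ whose radii increase with $z$. The radii will be chosen later. Let $J$ be the almost complex structure which is standard on the fibers and lifts the complex structure of $\Sigma$ to the horizontal planes. Then $\Omega$ is non-negative on $J$-complex lines.

\subsection{Areas and intersection numbers}

The \emph{gap vector} of a sequence $y_1\le\dots\le y_p$ in $[0,A]$ is $a=(a_0,\dots,a_p)$, where $a_i=y_{i+1}-y_i$, $y_0=0$ and $y_{p+1}=A$. A \emph{link} $L$ is a union of latitudes at levels $0<x_1<\dots<x_q<1$. It cuts $S^2$ into zones numbered $0,\dots,q$, whose areas form its gap vector.

\begin{defin}
A \emph{multisection bounded by $L$} is a $J$-holomorphic map $v=(\pi,w):S\to\Sigma\times S^2$ of a compact, possibly disconnected, Riemann surface, such that:

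$\bullet$ $\pi$ is a branched covering of degree $q$;

$\bullet$ over each boundary circle of $\Sigma$ lie $q$ boundary circles of $S$, and $w$ maps the $j$-th of them into $\{z=x_j\}$.

\noindent Its \emph{degree vector} $d=(d_0,\dots,d_q)$ lists the degrees of $w$ over the zones.
\end{defin}

\begin{prop}\label{prop-exist}
Given finitely many links, one can choose the radii so that each of these links, with $q$ circles say, bounds a multisection with $\sum_jd_j\le ql$.
\end{prop}

The proof is given in Section~\ref{sec-exist}.

\begin{lem}\label{lem-pos}
Let $v$ be a multisection bounded by $L$, with degree vector $d$.

{\rm(a)} If $L$ is symmetric about the equator and has gap vector $a$, then
\[
\sum_jh_-(x_j)\le qE+\langle a,d\rangle .
\]

{\rm(b)} Let $L'$ be a link whose circles lie in the open zones $y_1\le\dots\le y_p$ of $L$, and let $a'$ be the gap vector of $(y_i)$ in $[0,q]$. If $v'$ is a multisection bounded by $L'$, with degree vector $d'$, then
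\[
\sum_id_{y_i}+\langle a',d'\rangle\ge0 .
\]
\end{lem}

\begin{proof}
(a) By Stokes' formula, $0\le\int_Sv^*\Omega=\langle a,d\rangle-\int_{\partial S}v^*\Theta+qE$. The boundary integral is at least $\sum_jh_-(x_j)$.

(b) Each component of either curve has boundary, and the curves are disjoint near $\partial\Sigma$. So they meet in finitely many points, and $v\cdot v'\ge0$ by positivity of intersections \cite[Appendix E]{McS}. We compute $v\cdot v'$.

Let $W_j$ be the sum of the winding numbers about $0$ of the boundary loops of $w$ on the $j$-th circle. Then $W_j=d_{j-1}-d_j$. Define $W_i'$ in the same way. Cap off $\Sigma$ by discs, and extend each boundary loop $w(t)$ over its disc by $s\,w(t)$, $0\le s\le1$. We get cycles in $S^2\times S^2$ of bidegrees $(q,d_q)$ and $(p,d'_p)$. The intersection number of two caps over the same disc is minus the winding number of the outer loop. Therefore
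\[
pd_q+qd'_p=v\cdot v'-\sum_i\sum_{j>y_i}W_j-\sum_j\sum_{i:\,y_i\ge j}W'_i .
\]
The first double sum is $\sum_i(d_{y_i}-d_q)$. Since the $i$-th zone of $L'$ contains $a'_i$ circles of $L$, the second is $\langle a',d'\rangle-qd'_p$. Thus $v\cdot v'=\sum_id_{y_i}+\langle a',d'\rangle$.
\end{proof}

\subsection{Admissible vectors}

The following definition is by induction on $q\ge1$.

\begin{defin}
A vector $m=(m_0,\dots,m_q)\in\mathbf R^{q+1}$ is \emph{admissible} if $\sum_jm_j=q$ and the following holds. For every sequence of integers $y_1\le\dots\le y_p$ in $[0,q]$ with $1\le p<q$ and gap vector $a$, there is an admissible $m'\in\mathbf R^{p+1}$ such that
\begin{equation}\label{eq-adm}
\sum_{i=1}^pm_{y_i}\ge-\langle a,m'\rangle .
\end{equation}
\end{defin}

\begin{prop}\label{prop-red}
For every symmetric link with levels $x_1,\dots,x_q$ and gap vector $a$ there is an admissible $m\in\mathbf R^{q+1}$ with
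\[
\sum_jh_-(x_j)\le qE+l\,\langle a,m\rangle .
\]
\end{prop}

\begin{proof}
Build a tree of links, with the given link as its root. A link with $q'$ circles gets one child for each integer sequence $y_1\le\dots\le y_p$ in $[0,q']$ with $1\le p<q'$. This child is any link whose circles lie in the open zones $y_1,\dots,y_p$ of the parent. The tree is finite, so Proposition~\ref{prop-exist} gives multisections for all its links, with one and the same $J$.

Divide each degree vector by $l$. Then add a non-negative constant to its entries so that their sum becomes the number of circles. Increasing the entries preserves both inequalities of Lemma~\ref{lem-pos}. Part (b) shows, by induction from the leaves, that all the resulting vectors are admissible. Part (a), applied to the root, gives the claim.
\end{proof}

\section{The variation of an admissible vector}\label{sec-var}

This section is elementary. For $m\in\mathbf R^{q+1}$ and integers $0\le j\le q/2$ put
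\[
f_j=m_j+m_{q-j},\qquad s_j=\sum_{i=j}^{q-j}m_i,\qquad
V(m)=\sum_{1\le j\le q/2}|f_j-f_{j-1}| .
\]
Consider vectors with non-negative entries which are symmetric under $j\mapsto q-j$. Such a vector is a \emph{valley} if its entries do not increase towards the middle, and a \emph{hill} if they do not decrease towards the middle.

\begin{defin}
A function $X$ on $\mathbf R^{q+1}$ is \emph{$K$-dominated} if there is a hill $\rho$ with entries at most $K$ such that $X(m)\le\langle\rho,m\rangle+Kq^2$ for all admissible $m$.
\end{defin}

The hill must not depend on $m$. The constants add when the functions are added. Our aim is the following estimate.

\begin{thm}\label{thm-var}
There is a constant $K\ge2$ such that $V$ is $K$-dominated for all $q$.
\end{thm}

\subsection{A logarithmic estimate}

\begin{lem}\label{lem-valley}
If $m$ is admissible, then $s_j\ge-q^2$ for all $j$, and $\langle a,m\rangle\le2a_0q^2$ for every valley $a$.
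\end{lem}

\begin{proof}
We have $s_0=q$. For $j\ge1$ apply (\ref{eq-adm}) to $j,j+1,\dots,q-j$. Here $p=q-2j+1$ and the gap vector is $(j,1,\dots,1,j)$, so
\[
s_j(m)\ge-jp+(j-1)s_1(m'),
\]
with $s_1(m')=0$ if $p=1$. The case $j=1$ shows that $s_1\ge-q$ for all admissible vectors. Applying this to $m'$ gives $s_j\ge-(2j-1)p\ge-q^2$. Finally,
\[
\langle a,m\rangle=a_0s_0-\sum_{1\le j\le q/2}(a_{j-1}-a_j)s_j\le a_0q+a_0q^2 .\qedhere
\]
\end{proof}

The \emph{double} of a sequence $y_1\le\dots\le y_k$ in $[0,A/2]$ is the sequence $y_1,\dots,y_k,A-y_k,\dots,A-y_1$. Suppose that $A=q$, the $y_i$ are integers, $2k<q$, and the gap vector of the double is a valley. Then (\ref{eq-adm}) and Lemma~\ref{lem-valley} give
\begin{equation}\label{eq-sample}
f_{y_1}+\dots+f_{y_k}\ge-8y_1k^2 .
\end{equation}

\begin{lem}\label{lem-log}
There is a constant $C_0$ such that, for all $q$ and all $n\ge2$, the function $\sum_{j\le\min(n,q/2)}|f_j|$ is $(C_0\log n)$-dominated.
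\end{lem}

\begin{proof}
\emph{Single terms.} We have $|s_j|\le s_j+2q^2$, and $f_j$ equals $s_j-s_{j+1}$, $s_j$ or $2s_j$. So each $|f_j|$ is $4$-dominated. We may therefore assume $q\ge30$ and ignore the terms with $j<6$.

\emph{The middle third.} By (\ref{eq-sample}) with $k=1$,
\begin{equation}\label{eq-mid}
f_j\ge-4q\qquad(q/3\le j\le q/2).
\end{equation}
Hence the sum of $|f_j|$ over this range is at most $\sum f_j+8q^2$, and is $8$-dominated.

\emph{Dyadic blocks.} The remaining indices are covered by $O(\log n)$ intervals $[D,2D)$ with integers $6\le D\le q/5$. It suffices to show that $\sum_{D\le j<2D}|f_j|$ is $80$-dominated.

For $j\in[D,2D)$ take all the terms of $j,j+D,j+2D,\dots$ that are less than $q/2-D/4$. Write the last of them as $q/2-u$, so that $D/4<u\le5D/4$. Append the smallest integer $q/2-u'$ with $u'\le u/3$. Since $u'>u/3-1>-1/2$ and $2u'$ is an integer, we have $u'\ge0$. The double of this sequence has, up to the middle, the gaps
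\[
j,\ D,\dots,D,\ u-u',\ 2u' .
\]
They do not increase, because $2u'\le u-u'\le5D/6+1\le D$. They still do not increase if the first term $j$ is deleted from the sequence.

Let $\lambda_j$ and $\lambda'_j$ be the sums of $f$ over the sequence with and without its first term. Both sequences have at most $q/D$ terms and start below $3D$. By (\ref{eq-sample}), $\lambda_j,\lambda_j'\ge-24q^2/D$. Since $f_j=\lambda_j-\lambda'_j$,
\[
\sum_{D\le j<2D}|f_j|\le\sum_{D\le j<2D}(\lambda_j+\lambda'_j)+48q^2=\sum_{y\le q/2}c_yf_y+48q^2 .
\]
Here $c_y$ is $0$ on $[0,D)$, $1$ on $[D,2D)$ and $2$ on $[2D,q/2-D/2)$. On the remaining window $c_y\le8$, because distinct $j$ give distinct $u$, and each $u'$ comes from at most three values of $u$. The window lies in $[q/3,q/2]$. By (\ref{eq-mid}) we may raise $c_y$ to $8$ there, at the cost of $32q^2$. The sum then becomes $\langle\rho,m\rangle$ for a hill $\rho$ with entries at most $16$.
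\end{proof}

\subsection{Removing the logarithm}

The next lemma produces sequences whose terms can be moved independently.

\begin{lem}\label{lem-move}
Let $K\ge2$, and suppose that $V$ is $K$-dominated for $q=2k$. Let $r>0$ and $A\ge18Kkr$. Then there exist a number $D\in[6Kr,A/k]$, a non-decreasing function $\kappa:[D,A/2]\to[1,3]$, and points $x_1(\theta)<\dots<x_k(\theta)$ of $[D,A/2]$, $0\le\theta\le1$, with the following properties.

{\rm(a)} For every bounded measurable function $\phi$,
\[
\int_0^1\sum_i\phi(x_i(\theta))\,d\theta=\frac1D\int_D^{A/2}\kappa\,\phi\,dx .
\]

{\rm(b)} If $y_i\le A/2$ and $|y_i-x_i(\theta)|\le r$ for all $i$, then $0<y_1<\dots<y_k$. Moreover, the gap vector $a$ of the double of $(y_i)$ satisfies $\langle a,m\rangle\le18Ak$ for all admissible $m\in\mathbf R^{2k+1}$.
\end{lem}

\begin{proof}
Let $\rho$ be a hill dominating $V$, and put $\sigma=r\rho$. Set
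\[
\delta_i=D-\sigma_{i-1}-\sigma_i\quad(1\le i<k),\qquad\delta_k=D/3,\qquad
Y_i=D+\delta_1+\dots+\delta_i,
\]
where $D$ is determined by $Y_k=A/2$. Since $0\le\sigma_i\le Kr$,
\[
6Kr\le\frac A{3k}\le D\le\frac A{2k}+2Kr\le\frac Ak .
\]
In particular $\sigma_i\le D/6$, and the $\delta_i$ form a non-increasing sequence in $[D/3,D]$. Put $x_i(\theta)=Y_i-\theta\delta_i$, and let $\kappa=D/\delta_i$ on $[Y_{i-1},Y_i)$. This gives (a). Consecutive points $x_i(\theta)$ are at least $D/3>2r$ apart, which gives the first claim of (b).

Let $a(\theta)$ be the gap vector of the double of $(x_i(\theta))$. For $k\ge2$ the entries $0,\dots,k$ of $a(\theta)+\sigma$ are
\[
\begin{array}{ll}
D+\sigma_0,\ D-\sigma_0,\dots,D-\sigma_{k-2},\ 2D/3+\sigma_k&\text{for }\theta=1,\\[2pt]
2D-\sigma_1,\ D-\sigma_2,\dots,D-\sigma_{k-1},\ D/3+\sigma_{k-1},\ \sigma_k&\text{for }\theta=0.
\end{array}
\]
For $k=1$ they are $(D+\sigma_0,\,2D/3+\sigma_1)$ and $(4D/3+\sigma_0,\,\sigma_1)$. All these sequences are non-increasing. Since $a(\theta)$ is affine in $\theta$, the vector $a(\theta)+\sigma$ is always a valley, with first entry at most $2D$.

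Moving the $i$-th point by $\epsilon$, and its mirror image by $-\epsilon$, changes $\langle a,m\rangle$ by $\epsilon(f_{i-1}-f_i)$. Hence, by Lemma~\ref{lem-valley},
\begin{align*}
\langle a,m\rangle&\le\langle a(\theta),m\rangle+rV(m)
\le\langle a(\theta)+\sigma,m\rangle+4Krk^2\\
&\le16Dk^2+4Krk^2\le18Ak.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-var}]
Choose $K$ with $36+2C_0\log(37K)\le K$, and use induction on $q$. If $q<18K$, the claim follows from Lemma~\ref{lem-log}, since $V\le2\sum|f_j|$.

Otherwise apply Lemma~\ref{lem-move} with $A=q$, $r=1$ and $k=\lfloor q/(18K)\rfloor$. This is allowed because $2k<q$. We get $D\le q/k\le36K$. Extend $\kappa$ by zero to the left of $D$, and symmetrically about $q/2$.

Let $m\in\mathbf R^{q+1}$ be admissible. For $x$ in a unit cell $(j-1,j)\subset[0,q/2]$, let $\xi(x)$ be an endpoint of the cell at which $f$ is smaller. If $q$ is odd, put $\xi=(q-1)/2$ on the remaining half-cell. By (\ref{eq-adm}) and Lemma~\ref{lem-move}(b),
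\[
\sum_if_{\xi(x_i(\theta))}\ge-18qk
\]
for almost all $\theta$. Integrating over $\theta$ gives $\int_0^{q/2}\kappa(x)f_{\xi(x)}\,dx\ge-18q^2$. On the cell $(j-1,j)$ we have $2f_\xi=f_{j-1}+f_j-|f_j-f_{j-1}|$. Therefore
\[
\sum_{1\le j\le q/2}|f_j-f_{j-1}|\int_{j-1}^j\kappa\ \le\ \langle\rho,m\rangle+36q^2,
\qquad\text{where }\rho_j=\int_{j-1}^{j+1}\kappa .
\]
The vector $\rho$ is a hill with entries at most $6$, and it does not depend on $m$. So the part of $V$ with $j\ge D+1$ is $36$-dominated. The rest of $V$ is $2C_0\log(37K)$-dominated by Lemma~\ref{lem-log}.
\end{proof}

\section{Proof of Theorem~\ref{thm-action} and of the lower bound}\label{sec-lower}

\begin{proof}[Proof of Theorem~\ref{thm-action}]
Take $K$ from Theorem~\ref{thm-var} and put $C_1=36K$. Apply Lemma~\ref{lem-move} with $A=1$ and $k=\lfloor1/(18Kr)\rfloor$. Then $2r<D\le1/k\le C_1r$. The function $\kappa_r=\kappa/(kD)$, extended by zero to $[0,D)$, is a probability density with the stated properties.

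Let $E>\Upsilon_l(\CC_H)$, and let $y_i<1/2$ be within $r$ of $x_i(\theta)$. Proposition~\ref{prop-red}, applied to the double of $(y_i)$, gives $2\sum_ih_-(y_i)\le2kE+18kl$. Since $h_-$ is even and continuous,
\[
\frac1k\sum_i\ \max_{|y-x_i(\theta)|\le r}h_-(y)\le E+9l .
\]
Integrate over $\theta$ and let $E$ tend to $\Upsilon_l(\CC_H)$.
\end{proof}

Put $O_n(h)=\frac1n\sum_{j=1}^{n-2}\osc(h,[\frac jn,\frac{j+1}n])$, where $\osc=\max-\min$. Directly from the definitions,
\begin{equation}\label{eq-osc}
O_n(h)\le2\RS_n(h),\qquad
\Big|\int_{1/n}^{1-1/n}h\Big|\le\RS_n(h)\le O_n(h)+\Big|\int_{1/n}^{1-1/n}h\Big| .
\end{equation}

\begin{prop}\label{prop-lower}
Suppose that on $\{1/n\le z\le1-1/n\}$ every $H_i^t$ is a function of $z$. Then $\RS_n(h_-)\le C(\Upsilon_l(\CC_H)+l)$.
\end{prop}

\begin{proof}
Write $h=h_-$ on $[1/n,1-1/n]$, and let $E>\Upsilon_l(\CC_H)$. Passing to the inverse classes preserves $\Upsilon_l$ and replaces $h$ by $-h$. So our inequalities apply to both $h$ and $-h$.

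For $1/n\le x<1/2$ take $q=\lceil1/x\rceil$ equally spaced levels from $x$ to $1-x$. Their gap vector is a valley with first entry $x$. After the two outer levels are deleted, it is a valley with first entry at most $2x$. Apply Proposition~\ref{prop-red} and Lemma~\ref{lem-valley} to both links, and subtract. This gives $2|h(x)|\le2qE+6lxq^2$. Since $q\le2/x\le2n$,
\begin{equation}\label{eq-point}
|h|\le n(2E+12l)\quad\text{on }[1/n,1-1/n].
\end{equation}
This proves the claim for $n<C_1$.

For $n\ge C_1$ put $r=1/n$. Adding the inequalities of Theorem~\ref{thm-action} for $h$ and $-h$, we get
\[
\int_0^{1/2}\kappa_r(x)\osc(h,[x-r,x+r])\,dx\le2E+18l .
\]
Hence the cells contained in $[C_1r,1-C_1r]$ contribute at most $4E+36l$ to $O_n(h)$. There are at most $2C_1+2$ other cells, and they are controlled by (\ref{eq-point}). Thus $O_n(h)\le C(E+l)$.

It remains to bound one Riemann sum. Apply Proposition~\ref{prop-red} to the levels $j/n$, $1\le j<n$. All gaps equal $1/n$, so $|\sum_jh(j/n)|\le nE+l$. By (\ref{eq-point}) we may drop the last term, which leaves the Riemann sum at the left endpoints.
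\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm-main}]
The non-trivial element of $\pi_1\Ham(S^2)$ is the full rotation, of length $1/2$. So computing $\Upsilon_l$ in $\Ham(S^2)$ instead of the universal cover changes it by at most $1/2$. Choose smooth normalized even functions $u_i$, constant near $0$ and $1$, with $|u_i-H_i^\sharp|\le1$. By Theorem~\ref{thm-sym}(b) and bi-invariance,
\begin{equation}\label{eq-approx}
|\Upsilon_l(\CC_H)-\Upsilon_l(\CC_u)|\le20l+1,\qquad
\Big|\RS(h)-\RS\Big(\sum u_i\Big)\Big|\le l .
\end{equation}
Now apply Proposition~\ref{prop-lower} to $u=(u_1,\dots,u_l)$, for all $n$.
\end{proof}

Take $l=1$, apply this bound to the normalization of $tG$, and let $t\to\infty$. We find that every smooth function $G$ on $S^2$ satisfies
\begin{equation}\label{eq-sharp}
\RS(G^\sharp)\le C\max|G| .
\end{equation}

\section{Proof of the upper bound in Theorem~\ref{thm-main}}\label{sec-upper}

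\begin{prop}\label{prop-dec}
Every smooth even function $h$ that is constant near $0$ can be written as $h=G_1^\sharp+\dots+G_4^\sharp+g$. Here the functions $G_i$, $G_i^\sharp$ and $g$ are smooth, and $|G_i|,|g|\le C\RS(h)$.
\end{prop}

Functions of the height commute. So the proposition and Theorem~\ref{thm-sym}(b) give $\|\varphi_h\|\le C\RS(h)+76$. Apply this to $h=\sum u_i$. Since $\Upsilon_l(\CC_u)\le\|\varphi_h\|+1/2$, the upper bound follows from (\ref{eq-approx}). It remains to prove the proposition.

\subsection{A dyadic packing of rings}

A \emph{ring of type $[a,b]$} is the image of $\{a\le z\le b\}$ under a Hamiltonian diffeomorphism. It carries the transported coordinate $z$. Every smooth closed disc of area $b$ is a ring of type $[0,b]$. By Theorem~\ref{thm-sym}(a), a function $\phi$ of the transported coordinate has symmetrization $\phi^{ev}$. Symmetrizations add when the differentials have disjoint supports.

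Fix $0<\lambda\le1$ and $N$. Put $I_{k,j}=\lambda2^{-k}[j,j+1]$ for $1\le k\le N$ and $0\le j<2^{k-1}$. Suppose that integers $n_{k,j}\ge0$ are given for $j\ge1$, with
\begin{equation}\label{eq-pack}
n_{k+1,j}\le n_{k,\lfloor j/2\rfloor}\quad(j\ge2),\qquad
n_{k+1,1}+\sum_{j\ge1}n_{k,j}\le2^k .
\end{equation}
We construct $N$ generations of disjoint rings. Generation $k$ has $2^k$ members: $n_{k,j}$ rings of type $I_{k,j}$ for each $j\ge1$, and otherwise discs of type $I_{k,0}$.

Generation $1$ consists of two discs. To pass from $k$ to $k+1$, cut every member into two rings of equal area along a level of its coordinate. A disc yields a disc and a ring of type $I_{k+1,1}$. By (\ref{eq-pack}) we obtain at least $n_{k+1,j}$ rings of type $I_{k+1,j}$ for each $j\ge1$. Keep exactly that many and call the others \emph{surplus}. Replace each surplus ring by a disc of almost the same area in its interior.

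At each step we shrink the rings slightly to separate their boundaries. The actual types are then as close to the nominal ones as we wish. For a disc $U$, let $\chi_U$ be a cut-off function of its coordinate, supported in $U$ and equal to $1$ outside a thin collar. For a surplus ring $Z$ define $\chi_Z$ in the same way. The collars are chosen to be disjoint from everything constructed later.

\subsection{Proof of Proposition~\ref{prop-dec}}

Put $R=\RS(h)$; we may assume $R>0$. Even functions are described by their restrictions to $[0,1/2]$. We call $B_k=[2^{-k-1},2^{-k}]$, $k\ge1$, the \emph{blocks}.

\medskip\noindent{\bf Step 1: removing the oscillation inside the blocks.}
Let $\lambda=1$ and $M=6R$. Choose $N$ so that $h$ oscillates by at most $M$ on each $I_{N,j}$. Let $\nu$ be the step function equal to $\lfloor h(j2^{-N})/M\rfloor$ on $I_{N,j}$, ignoring endpoints. Then $|h-M\nu|\le2M$.

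Put $n_{k,j}=\osc(\nu,I_{k,j})\le\osc(h,I_{k,j})/M+1$. By (\ref{eq-osc}) and evenness, $\sum_{j\ge1}\osc(h,I_{k,j})\le2^kR$. Hence
\[
n_{k+1,1}+\sum_{j\ge1}n_{k,j}\le(2^{k+1}+2^k)/6+2^{k-1}=2^k,
\]
and (\ref{eq-pack}) holds. For $j\ge2$ put
\[
e_{k,j}=\min_{I_{k,j}}\nu-\min_{I_{k-1,\lfloor j/2\rfloor}}\nu .
\]
Then $0\le e_{k,j}\le n_{k-1,\lfloor j/2\rfloor}-n_{k,j}$, which is the number of surplus rings of type $I_{k,j}$. Select $e_{k,j}$ of these rings. Let $G_1=2M\sum(\chi_Z-\chi_U)$, where $Z$ runs over all the selected rings and $U$ is the disc replacing $Z$. The summands have disjoint supports, so $|G_1|\le2M$. The function $G_1^\sharp$ is arbitrarily close in $L^1$ to
\[
M\sum_k\sum_{j\ge2}e_{k,j}(\mathbf 1_{I_{k,j}}-\mathbf 1_{I_{k,0}}).
\]
By telescoping, this differs from $M\nu$ by a function constant on each block. So $h_1=h-G_1^\sharp$ is within $L^1$-distance $CR$ of a function constant on each block. It is constant near $0$, and $\RS(h_1)\le CR$ by (\ref{eq-sharp}).

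\medskip\noindent{\bf Step 2: removing the block averages.}
Choose a new $N$ so that $h_1$ is constant on $[0,2^{-N}]$. Put $c_k=2\int_0^{2^{-k}}h_1$. By (\ref{eq-osc}), $|c_k|\le2\RS(h_1)$. The average of $h_1$ over $B_k$ is $b_k=2^k(c_k-c_{k+1})$; put $b_0=0$. Use the packing with all $n_{k,j}=0$, and define
\[
G_2=\sum_{k=1}^N2^{1-k}(b_k-b_{k-1})\sum_{U\text{ of generation }k}\chi_U .
\]
Every value of $G_2$ lies between two consecutive partial sums
\[
\sum_{i\le k}2^{1-i}(b_i-b_{i-1})=c_1+c_k-2c_{k+1},
\]
the empty sum being $0$. So $|G_2|\le CR$. The function $G_2^\sharp$ equals $b_N$ near $0$. It is arbitrarily close in $L^1$ to $\sum_{k\le N}(b_k-b_{k-1})\mathbf 1_{[0,2^{-k}]}$, which is the block average of $h_1$.

Thus $h_2=h_1-G_2^\sharp$ vanishes near $0$. By Step 1 it satisfies $\int|h_2|\le CR$, and $\RS(h_2)\le CR$ by (\ref{eq-sharp}). Now (\ref{eq-osc}) gives $\RS(|h_2|)\le R'$, with $R'=CR$.

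\medskip\noindent{\bf Step 3: the remainder.}
Choose $N$ so that $h_2=0$ on $[0,2^{1-N}]$. The two grids with $\lambda=1$ and $\lambda=1/\sqrt2$ have no common non-zero point. A partition of unity therefore splits $h_2$ into three smooth pieces, each bounded by $|h_2|$ in absolute value. One piece is supported in $[1/4,1/2]$, and is bounded by $4R'$. Each of the other two is supported in the interiors of the intervals $I_{N,j}$, $j\ge1$, of one of the grids.

Let $\phi$ be one of these two pieces, and use its grid. A cell of length $2^{-k-1}$ meets at most two of the intervals $I_{k,j}$. Hence $\sum_{j\ge1}\max_{I_{k,j}}|h_2|\le2^{k+2}R'$, and the numbers
\[
n_{k,j}=\Big\lfloor\max_{I_{k,j}}|h_2|/(12R')\Big\rfloor
\]
satisfy (\ref{eq-pack}). Whenever $n_{N,j}\ge1$, place the function $2\phi\,\mathbf 1_{I_{N,j}}/n_{N,j}$ on each of the $n_{N,j}$ rings of type $I_{N,j}$ in the last generation. The resulting smooth function on $S^2$ is bounded by $48R'$. Its symmetrization equals $\phi$ on these intervals and vanishes elsewhere. On the other intervals $|\phi|\le12R'$.

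The two grids give $G_3$ and $G_4$. What is left of $h_2$ is bounded by $28R'$, and we take it as $g$. \qed

\section{Proofs of Theorems~\ref{thm-gap} and \ref{thm-twist}}

\begin{proof}[Proof of Theorem~\ref{thm-gap}]
Fix a large $n$. Choose $\xi_j\in(\frac jn,\frac{j+1}n)$, $1\le j\le n/4-1$, so that the numbers $1/2-\xi_j$ have pairwise irrational ratios. Let $g\ge0$ be a smooth even function made of bumps of height $1/\xi_j$, centered at $\xi_j$ and $1-\xi_j$, each supported within $\epsilon$ of its center. Then
\[
\RS_n(g)\ge2\sum_j\frac1{j+1}\ge2\log n-C .
\]

We claim that for small $\epsilon$ all the averages of $g$ in (\ref{eq-link}) are at most $8$. If the progression meets the support of $g$, then $B\le1/4$ and its step is at least $1/(2k)$. Each bump then contains at most $1+4k\epsilon$ of its terms. So the average is at most $2(1/k+4\epsilon)\sum_j1/\xi_j$. This is at most $1$ if $k>k_0(n)$ and $\epsilon$ is small.

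For $k\le k_0$, the ratios of the non-zero distances from the terms to $1/2$ belong to a finite set of rational numbers. Hence, for small $\epsilon$, at most one symmetric pair of terms lies in the support. If this pair is near $\xi_j$ and $1-\xi_j$, then $\xi_j\ge1/(2k+2)$. The average is thus at most $2(2k+2)/k\le8$.

The mean of $g$ tends to $0$ with $\epsilon$. Put $h=(g-\int g)/8$ and apply Corollary~\ref{cor-growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-twist}]
Since $h$ vanishes on $[1/2,1]$, the numbers $\RS(h)$ and $\RS(h^{ev})$ are finite simultaneously. Let $\chi$ be a monotone cut-off function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $h_p(x)=\chi(px)h(x)$, where $p\ge16$ is a power of $2$. Then $\varphi_{h_p}\to\varphi_h$ uniformly.

Suppose that $R=\RS(h)<\infty$. By (\ref{eq-osc}), on each of $[1/p,2/p]$ and $[2/p,4/p]$ the integral of $h$ is at most $2R$ in absolute value, and the oscillation is at most $2pR$. So $|h_p|\le CpR$ on $[0,4/p]$. For $n\le p/2$ we have $\RS_n(h_p)=\RS_n(h)$. For $n>p/2$, every Riemann sum of $h_p$ differs from $\int_{2/p}^1h$ by at most $O_n(h)+CR$. Thus $\RS(h_p)\le CR$. This also bounds the mean of $h_p$, so the norms $\|\varphi_{h_p}\|$ are bounded by Theorem~\ref{thm-main}.

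For the converse we use \cite[Lemma 3.11]{CHS}: given an open disc in $S^2$, every Hamiltonian diffeomorphism sufficiently $C^0$-close to the identity is within Hofer distance $1$ of one supported in that disc. Let $\psi_j\to\varphi_h$ uniformly with $\|\psi_j\|\le E$, and fix $n$. Apply the lemma to $\psi_j\varphi_{h_p}^{-1}$ with $j$ and $p$ large. We find $\psi$, supported in $\{z<1/n\}$, such that $\|\psi\varphi_{h_p}\|\le E+1$.

The map $\psi$ is generated by a Hamiltonian supported in the same disc. So $\psi\varphi_{h_p}$ is generated by a normalized Hamiltonian satisfying the hypothesis of Proposition~\ref{prop-lower}, with $h_-=h^{ev}-c$ on $[1/n,1-1/n]$ for some constant $c$. Hence $\RS_3(h^{ev}-c)$ and $\RS_n(h^{ev}-c)$ are at most $C(E+1)$. The first estimate bounds $c$ independently of $n$. The second then bounds $\RS_n(h^{ev})$.
\end{proof}

\section{Proof of Proposition~\ref{prop-exist}}\label{sec-exist}

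\subsection{Maps with boundary on the Clifford torus}

The Clifford torus $T\subset(\CP^q,\omega_{FS})$ is monotone, with minimal Maslov number $2$. We use the pearl complex of Biran and Cornea \cite{BC1,BC2} over $\mathbf Q$, with the standard spin structure on $T$ and the Novikov variable set equal to $1$. We need three known facts.

\smallskip
\noindent$\bullet$ For a perfect Morse function on $T$ the pearl differential vanishes \cite{Cho,BC2}. In particular its minimum $o$ is a cycle.

\noindent$\bullet$ The quantum inclusion $b\in H_*(\CP^q;\mathbf Q)$ of $o$ is the class of a point plus classes of positive dimension \cite[Section 2.2]{BC2}. So $b\ne0$.

\noindent$\bullet$ The quantum homology ring of $\CP^q$ is $\mathbf Q[x]/(x^{q+1}-1)$. It has no nilpotent elements other than $0$.

\begin{lem}\label{lem-cliff}
Let $I$ be a compatible almost complex structure on $\CP^q$. Let $Y(\zeta,u):T_\zeta\Sigma\to T_u\CP^q$ be anti-linear maps depending continuously on $(\zeta,u)$. Then the problem
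\begin{equation}\label{eq-cr}
\bar\partial_Iu=Y(\zeta,u),\qquad u(\partial\Sigma)\subset T,
\end{equation}
has a solution of class $W^{1,p}$, $p>2$, with Maslov index at most $2ql$.
\end{lem}

\begin{proof}
The graphs of solutions are holomorphic for an almost complex structure on $\Sigma\times\CP^q$. This structure is tamed by the sum of $\omega_{FS}$ and a large area form on $\Sigma$, whose size depends only on $\max|Y|$. By monotonicity, a bound on the Maslov index bounds the area of the graph. All bubbles are $I$-holomorphic discs or spheres in the fibers. So the compactness theory is the usual one, although $Y$ need not be Hamiltonian.

First let $I$ and $Y$ be smooth and generic. By the facts above, the $l$-th quantum power $b^l$ is non-zero. Choose a linear subspace $Q$, of complex codimension $c\le q$, with $b^l\cdot[Q]\ne0$. Fix an interior point $\zeta_0\in\Sigma$, and a point $\zeta_i$ on the $i$-th boundary circle. Consider the configurations formed by a solution $u$ with $u(\zeta_0)\in Q$ and by $l$ pearly trajectories, from $o$ to $u(\zeta_1),\dots,u(\zeta_l)$. If their total Maslov index is $\mu$, they form a manifold of dimension
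\[
q(2-l)+\mu-2c-ql .
\]
Transversality is achieved for $u$ by varying $Y$, and for the pearls as in \cite{BC1}. Let $\mathcal N$ be the signed count for $\mu=2q(l-1)+2c\le2ql$.

The cobordism argument of \cite{BC1,BC2} shows that $\mathcal N$ is independent of $Y$ and of the conformal structure of $\Sigma$. Indeed, a generic one-parameter family has two kinds of ends. In the first kind, a disc splits off at some $\zeta_i$, or a pearl splits into two consecutive pearls. These ends cancel against those where a gradient segment shrinks to a point. In the second kind, a gradient segment breaks. These ends contribute zero in total, because $o$ is a cycle. A sphere bubble at $\zeta_0$ has codimension two. Any other bubble can be erased without affecting the incidence conditions; this lowers $\mu$ by at least $2$, so such bubbles do not occur.

Now pinch $l$ circles parallel to the boundary. The surface becomes a sphere containing $\zeta_0$, with $l$ discs attached at interior points. A disc with its pearly trajectory, evaluated at the node, is the configuration that defines $b$. Gluing at interior nodes \cite[Chapter 10]{McS} therefore gives $\mathcal N=\pm\,b^l\cdot[Q]\ne0$. Pearls have positive Maslov index, so (\ref{eq-cr}) has a solution of index at most $2ql$.

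In general, approximate $I$ smoothly and $Y$ uniformly by generic smooth data. Gromov compactness holds for curves of bounded area with totally real boundary conditions, even when the almost complex structures converge only uniformly \cite{IS}. The limit of the graphs consists of the graph of a $W^{1,p}$ solution and of bubbles in the fibers. The bubbles have positive Maslov index, so this solution has index at most $2ql$.
\end{proof}

\subsection{Passing to multisections}

Let $L$ be one of the given links, and let $r_1<\dots<r_q$ be the radii of its circles. There are finitely many links, so we can make all the ratios $r_{j+1}/r_j$ as large as we need, for all the links at once.

Identify the $q$-th symmetric product of $\mathbf C\cup\{\infty\}$ with $\CP^q$ by writing
\[
P(w)=\prod_{i=1}^q(w-w_i)=\sum_{j=0}^qr_{j+1}\cdots r_q\,c_j\,w^j .
\]
Let $T_L$ be the torus $\{|w_i|=r_i\}$. On it, $c_j$ is $C^\infty$-close to $\pm\prod_{i>j}w_i/r_i$, as a function of the arguments of the $w_i$. Hence $T_L$ is $C^\infty$-close to $T$.

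Near $T$ write $\omega_{FS}=d\eta$ with $\eta|_T=0$. Since $T_L$ is totally real, there is a $C^\infty$-small function $\phi$ with $(\eta+d^c\phi)|_{T_L}=0$. The form $\omega_{FS}+dd^c\phi$ is K\"ahler. For this form $T_L$ is Lagrangian, with the same relative periods as $T$. By Moser's argument this pair is symplectomorphic to $(\omega_{FS},T)$. So Lemma~\ref{lem-cliff} applies to $T_L$ and the standard complex structure.

The $J$-holomorphic local sections of $\Sigma\times S^2$ are the solutions of an equation $\bar\partial w=X(\zeta,w)$ with $X$ smooth. Push $(X(\zeta,w_1),\dots,X(\zeta,w_q))$ forward by the holomorphic quotient map $(S^2)^q\to\CP^q$. By symmetry this defines a continuous term $Y$. Let $u$ be the solution given by Lemma~\ref{lem-cliff}.

Near a point of $\Sigma$, choose an affine coordinate in which all the roots of $u$ are finite. Let $\Delta=\prod_{i\ne j}(w_i-w_j)$ be the discriminant. Since $X$ is Lipschitz in $w$, we have
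\[
|\bar\partial(\Delta\circ u)|\le\mathrm{const}\cdot|\Delta\circ u| .
\]
The roots are distinct along $\partial\Sigma$. By the similarity principle \cite[Section 2.3]{McS}, they are distinct outside a finite set.

Over the complement of this set the roots form a $q$-sheeted covering, and each root solves $\bar\partial w=X(\zeta,w)$. Complete it to a branched covering $\pi:S\to\Sigma$. The root extends to a continuous map $w:S\to S^2$. This map solves the pulled-back equation outside finitely many points, hence weakly everywhere, and it is smooth by elliptic regularity. So $(\pi,w)$ is a multisection bounded by $L$.

Finally, the Maslov index of $u$ is twice the sum of its intersection numbers with the hyperplanes $\{c_j=0\}$. Take $w^*$ in the $j$-th zone with $|w^*|/r_j$ and $r_{j+1}/|w^*|$ both large; one of these conditions is void for $j=0$ and for $j=q$. On $T_L$ the $j$-th term of $P(w^*)$ exceeds the sum of the others in absolute value. So $\{c_j=0\}$ can be deformed to $\{P(w^*)=0\}$ through hyperplanes missing $T_L$. The intersection number of $u$ with the latter hyperplane is $d_j$. Hence $2\sum_jd_j\le2ql$. \qed

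\end{document}
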